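\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\asym}{asym}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{Symmetry conjecture}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[$L^\infty$-Delaunay triangulations and the symmetry conjecture]{$L^\infty$-Delaunay triangulations and the symmetry conjecture for pseudo-Anosov maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
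The symmetry conjecture of Farb, Leininger and Margalit predicts that a pseudo-Anosov map of small dilatation is the product of a map of finite order and a map supported on a subsurface of bounded complexity. We disprove it. In our examples the complexity of the subsurface must grow linearly with the genus $g$. If the map of finite order is allowed to act on a surface of a different genus, we show that complexity $O(g^{1-\delta})$ always suffices, and that complexity of order $\sqrt g$ can be necessary. We compare pseudo-Anosov maps with maps of finite order by sorting the triangles of $L^\infty$-Delaunay triangulations into stacks.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S_g$ be a closed oriented surface of genus $g \geq 2$, and let $\lambda(f)$ denote the dilatation of a pseudo-Anosov mapping class $f$ of $S_g$. Penner proved in \cite{penner} that the least value of $\log\lambda(f)$ is comparable to $1/g$. One therefore calls $f$ \emph{$P$-small} if $\lambda(f)^{2g-2} \leq P$. Penner's examples are products of a rotation of order $g$ with three Dehn twists. McMullen showed in \cite{mcmullen} that small maps of unbounded genus also arise from the different fibrations of a single hyperbolic $3$-manifold, and this method led to the examples of \cite{hironaka}, \cite{aaber-dunfield} and \cite{kin-takasawa}. Conversely, Farb, Leininger and Margalit proved in \cite{flm} that finitely many $3$-manifolds account for all $P$-small maps, once the singular orbits are drilled out. Another proof is given in \cite{agol} and \cite{agol-tsang}.

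This finiteness theorem describes the mapping tori. For the maps themselves, Farb, Leininger and Margalit conjectured that Penner's picture is the general one; see \cite{margalit}, and also \cite{hironaka-quotient}. Let us define the \emph{complexity} of a compact, possibly disconnected, surface to be the sum of its Betti numbers.

\begin{conj}
For every $P$ there is a $K$ such that every $P$-small map is the product of a mapping class of finite order and a mapping class supported on a subsurface of complexity at most $K$.
\end{conj}

To our knowledge the conjecture has remained open, and no general upper bound on $K$ that is sublinear in $g$ has been known. We show that there is no such bound.

\begin{thm}\label{intro main}
There are a constant $c>0$ and, for all large $g \equiv 2 \pmod{12}$, pseudo-Anosov maps $f_g$ of $S_g$ with $\lambda(f_g)^{2g-2} \to 17+12\sqrt2$, such that
\[
\rank\big((f_g)_* - \rho_* : H_1(S_g;\Q) \to H_1(S_g;\Q)\big) \geq cg
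\]
for every mapping class $\rho$ of finite order. Consequently, if $f_g = \rho h_1 \cdots h_k$ with $h_i$ supported on $Y_i$, then the complexities of the $Y_i$ sum to at least $cg$. The symmetry conjecture is false for every $P > 17+12\sqrt2$.
\end{thm}

One may try to repair the conjecture by letting $\rho$ act on another surface. Let $f$ and $f'$ be mapping classes of closed connected surfaces $S$ and $S'$. We write $d(f,f') \leq K$ if, for some representatives, there are compact subsurfaces $X_0 \subset X \subset S$ and an orientation-preserving embedding $\iota: X \to S'$ such that
\[
f(X_0) \subset X, \qquad \iota \circ f = f' \circ \iota \text{ on } X_0,
\]
and the closures of $S \setminus X_0$ and $S' \setminus \iota(X_0)$ have complexity at most $K$. The \emph{asymmetry} $\asym(f)$ is the least $K$ such that $d(f,\rho) \leq K$ for some $\rho$ of finite order, on a closed connected surface of any genus. The symmetry conjecture would make $\asym$ bounded on $P$-small maps. This weaker statement is also false, but it holds with a power saving in place of a bound.

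\begin{thm}\label{intro asymmetry}
\leavevmode
\begin{enumerate}
\item\label{upper} For every $P$ there are $C,\delta>0$ such that every $P$-small map $f$ of $S_g$ satisfies $\asym(f) \leq Cg^{1-\delta}$.
\item\label{lower} There are $P$ and $c>0$ such that, for infinitely many $g$, some $P$-small map $f$ of $S_g$ satisfies $\asym(f) \geq c\sqrt g$.
\end{enumerate}
\end{thm}

Our tool is the $L^\infty$-Delaunay triangulation, which was introduced in \cite{gueritaud} as a description of the veering triangulations of \cite{agol}. Zykoski \cite{zykoski} uses it to reduce a stratum of abelian differentials to finitely many combinatorial patterns with linear parameters, and then classifies the unbounded behavior that is left over. We apply the same triangulation, though not the theorems of \cite{zykoski}, to short closed Teichm\"uller geodesics, where a similar picture appears. Here the parameters count the triangles in finitely many stacks, and the unbounded behavior is that of cyclic covers. The resemblance between cyclic covers and the fibers approaching a fixed rational class is known; see \cite{mcmullen} and \cite{hironaka-quotient}. We need a version that is uniform in the rational class. Our obstruction is a form of the signature function of \cite{levine} and \cite{tristram}.

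\subsubsection*{Overview of the main argument}

Consider the cyclic cover of degree $m$ of the sphere with four branch points and local monodromies $1$, $4$, $-3$, $-2$. Its genus satisfies
\begin{equation}\label{model genus}
2g-2 = 2m - \sum_{c=1}^4 \gcd(c,m),
\end{equation}
and as $m$ varies, this genus skips every $g \equiv 2 \pmod{12}$. Now take a pseudo-Anosov map of the four-punctured sphere. Its mapping torus has other fibrations whose monodromies agree with the deck transformations of these covers outside a bounded subsurface. That subsurface can hold an extra handle or two, and so these fibers can have the skipped genera.

It remains to show that no other map of finite order can imitate the deck transformation. We use four signatures, each of size comparable to $g$. For a map of finite order, each branch point contributes substantially to at most one of them. By the Riemann--Hurwitz formula, each branch point also costs genus. Our covers achieve their signatures at the least possible cost, and any imitation is forced to satisfy (\ref{model genus}).

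\subsubsection*{Outline of the paper}

In Section \ref{weights section} we compare monodromies with deck transformations and prove the upper bound in Theorem \ref{intro asymmetry}. In Section \ref{signature section} we define the signatures. In Section \ref{rigidity section} we construct our examples and determine the branching of the maps of finite order that are close to them. Section \ref{proof section} deduces the two lower bounds. The appendix contains an elementary estimate for cotangent sums.

\section{Delaunay weights}\label{weights section}

Let $\phi: F \to F$ be a pseudo-Anosov map that is \emph{fully punctured}, meaning that all of its singularities are punctures. Let $M$ be its mapping torus, with the suspension flow. We pass freely between punctures and boundary circles. We write $|u|$ for the Thurston norm of $u \in H^1(M;\R)$. A \emph{cross-section} is a properly embedded surface that is transverse to the flow and meets every orbit in bounded time.

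\begin{thm}[\cite{thurston-norm}, \cite{fried}; see also \cite{mcmullen}]\label{fibered cone}
The classes of closed $1$-forms that are nonsingular on $M$ and on $\partial M$ make up finitely many disjoint open convex cones. Let $\mathcal C$ be the one containing the class dual to $F$.
\begin{enumerate}
\item Every primitive integral $u \in \mathcal C$ is dual to a cross-section. Every such cross-section $F_u$ is connected, satisfies $-\chi(F_u) = |u|$, and has a fully punctured pseudo-Anosov first return map $\phi_u$, which up to conjugacy depends only on $u$.
\item The function $u \mapsto |u|\log\lambda(\phi_u)$ extends continuously to the space of rays of $\mathcal C$, and tends to infinity at the boundary of that space.
\end{enumerate}
\end{thm}

We write $S_u$ for the closed surface obtained by filling the punctures of $F_u$, and $f_u$ for the induced mapping class. If no puncture is $1$-pronged, then $f_u$ is pseudo-Anosov with dilatation $\lambda(\phi_u)$.

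\begin{thm}[\cite{flm}]\label{finiteness}
For each $P$, puncturing the $P$-small maps at their singularities produces only finitely many mapping tori, up to homeomorphism.
\end{thm}

\subsection{The $L^\infty$-Delaunay triangulations of a cone}

Give $F$ a flat structure whose horizontal and vertical foliations are the invariant foliations of $\phi$, and deform it by $\mathrm{diag}(e^t,e^{-t})$. For $t$ outside a discrete set, the triangles inscribed in maximal immersed axis-parallel squares, with no punctures in their interiors, form an ideal triangulation of $F$. This is the \emph{$L^\infty$-Delaunay triangulation}. At the exceptional times some square meets four punctures, and its diagonal flips. Attaching one tetrahedron for each flip in a period of $\phi$ yields an ideal triangulation $\mathcal T$ of $M$, which is Agol's veering triangulation \cite{gueritaud}.

\begin{thm}[{\cite[Proposition 2.7]{minsky-taylor}, \cite[Theorem 5.1]{lmt}}]\label{common triangulation}
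Every primitive integral class in $\mathcal C$ gives the same triangulation $\mathcal T$. Its $2$-skeleton can be realized as a branched surface positively transverse to the flow.
\end{thm}

Thus each $L^\infty$-Delaunay triangulation of each $F_u$ is a cross-section made of faces of $\mathcal T$.

\begin{defn}
Along an edge of $\mathcal T$, the incident sides of faces fall into a left group and a right group, each ordered from bottom to top by the flow. A \emph{weight system} $w$ assigns a nonnegative integer $w(t)$ to each face $t$, so that along each edge the two groups have the same total weight. An $L^\infty$-Delaunay triangulation of some $F_u$ gives a weight system, by counting its triangles over each face. A \emph{Delaunay weight} is a nonempty finite sum of such systems.
\end{defn}

\begin{defn}\label{stack definition}
For a side $i$ of a face $t$, let $o_w(t,i)$ be the total weight of the sides below it in its group. This is linear in $w$. We build a surface $F_w$ near the $2$-skeleton as follows. Over each face $t$, stack triangles $(t,j)$, $0 \leq j < w(t)$, along the flow. Give side $i$ of $(t,j)$ the \emph{height} $o_w(t,i)+j$, and glue it to the side of the same height in the opposite group.
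\end{defn}

The class $[w]$ dual to $F_w$ is linear in $w$, and every integral class in $\mathcal C$ is $[w]$ for some Delaunay weight $w$. If $w$ is a Delaunay weight, then $F_w$ is transverse to the flow and has a triangle over every face used by some cross-section, so it is a cross-section itself. If moreover $u=[w]$ is primitive, we may therefore take $F_u = F_w$. This surface has $2|u|$ triangles and $3|u|$ edges. \emph{Its first return map sends $(t,j)$ to $(t,j+1)$ whenever $j+1<w(t)$}, commuting with the projection to $t$.

\subsection{Monodromies are close to deck transformations}

\begin{prop}\label{comparison}
Let $W$ and $w$ be Delaunay weights whose classes $u$ and $v$ are primitive. Let $n \geq 1$ be such that $u: H_1(F_v;\Z) \to \Z/n$ is onto, and put
\[
E = \sum_t |W(t) - n\,w(t)|.
\]
Let $S'$ be obtained by filling the punctures of the $\Z/n$-cover of $F_v$ with monodromy $-u$, and let $\rho: S' \to S'$ be the deck transformation $1 \in \Z/n$. Then
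\[
d(f_u,\rho) \leq C_0\,|v|\,(E+1)
\]
for an absolute constant $C_0$.
\end{prop}

\begin{proof}
Suppose that side $i$ of $(t,j)$ is glued in $F_w$ to side $i^*$ of $(t^*,j^*)$, so that
\begin{equation}\label{equal heights}
o_w(t,i) + j = o_w(t^*,i^*) + j^*.
\end{equation}
Assign to this crossing the integer
\[
z = o_{W-nw}(t,i) - o_{W-nw}(t^*,i^*).
\]
A face occurs at most three times along an edge, so $|z| \leq 3E$.

This defines a cocycle on the dual graph of $F_w$. By (\ref{equal heights}), it differs by a coboundary from $o_W(t,i) - o_W(t^*,i^*)$. A path passing from just below the stack of $F_W$ over $t$ to just below the stack over $t^*$ crosses $F_W$ algebraically $o_W(t^*,i^*) - o_W(t,i)$ times. Hence $z$ represents $-u|_{F_v}$. We may therefore describe $S'$ as the union of triangles $(t,j,r)$, $0 \leq r < n$, where $(t,j,r)$ is glued to $(t^*,j^*,r+z \bmod n)$, and $\rho$ adds $1$ to $r$ modulo $n$.

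Whenever $nj+r<W(t)$, match the triangle $(t,j,r)$ of $S'$ with the triangle $(t,nj+r)$ of $F_W$. Side $i$ of the latter has height
\[
n\big(o_w(t,i)+j\big) + r + o_{W-nw}(t,i).
\]
Call an edge of $S'$ \emph{good} if both of its triangles are matched and $0 \leq r+z<n$. By (\ref{equal heights}), the two sides forming a good edge have the same height in $F_W$, so they are glued there too. Call a triangle $(t,j,r)$ \emph{very good} if $r+1<n$ and $nj+r+1<W(t)$, and call a good edge \emph{very good} if both of its triangles are. Both $f_u$ and $\rho$ send a very good triangle $(t,j,r)$ to $(t,j,r+1)$, commuting with the projection to $t$. They send very good edges to good edges.

Each of the $3|v|$ edges of $F_w$ has at most $3E+1$ lifts for which $r$ or $r+z$ lies outside $[0,n-2]$. At most $E$ triangles with $r \leq n-2$ fail to be very good. So all but $O(|v|(E+1))$ edges of $S'$ are very good. The same holds in $S_u$, which has at most $3E/2$ more edges than $S'$.

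In each of the two surfaces, let $Z$ be the union of the closed unmatched triangles and the closed edges that are not good. Let $Z_0 \supset Z$ be the union of the closed triangles and edges that are not very good. The matching is a homeomorphism $\iota$ between the complements of $Z$, since a circuit around a vertex outside $Z$ uses only gluings common to both surfaces. It satisfies $\iota f_u = \rho\,\iota$ off $Z_0$. Let $X_0$ be the complement of an open regular neighborhood of $Z_0$, chosen in the same way in corresponding triangles. Let $X \subset S_u \setminus Z$ be a compact subsurface containing $X_0 \cup f_u(X_0)$. The complements of $X_0$ and $\iota(X_0)$ retract to the two complexes $Z_0$, which have $O(|v|(E+1))$ cells.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro asymmetry}(\ref{upper})]
By Theorems \ref{fibered cone} and \ref{finiteness}, we may fix $M$ and $\mathcal C$ and assume $f=f_u$ with $u \in \mathcal C$. Constants may depend on $M$, $\mathcal C$ and $P$. We may assume that $|u|$ is large, and hence that $b = \dim H^1(M;\R) \geq 2$. Since $f$ has at most $4g-4$ singularities, $|u| \leq 6g-6$ and $|u|\log\lambda(f) \leq 3\log P$. By Theorem \ref{fibered cone}, there is a constant $\eta>0$ such that $\mathcal C$ contains the ball of radius $2\eta|u|$ about $u$.

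Put $Q=|u|^{1/3}$. Dirichlet's approximation theorem gives an integer $1 \leq q \leq Q$ and an integral class $v$ at distance $O(Q^{-1/b})$ from $qu/|u|$. With $s=|u|/q$ and $A=|u-sv|$, we have
\[
0<|v| \leq 2Q, \qquad |v|\,A = O\big(|u|\,Q^{-1/b}\big).
\]
These estimates survive dividing $v$ by a positive integer and multiplying $s$ by it, so we may take $v$ primitive. As $A=o(|u|)$, we have $s|v| \sim |u|$, and $\mathcal C$ contains the ball of radius $\eta|v|$ about $v$.

The image of $H_1(F_v;\Z)$ in $H_1(M;\Z)$ is the kernel of $v$. So $u$ maps it onto $J\Z$, where $J$ is the greatest common divisor of the $2\times2$ minors of $(u,v)$ in a fixed integral basis. Since $u \neq v$, we have $1 \leq J = O(|u|^2)$. If $J$ has $\omega$ distinct prime factors, then by inclusion--exclusion every interval of length greater than $4^\omega$ contains an integer prime to $J$. Also $4^\omega = O(J^{1/12})$. We may thus choose $n$ prime to $J$ with
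\[
\frac{A}{\eta|v|} < s-n \leq \frac{A}{\eta|v|} + O\big(|u|^{1/6}\big).
\]
Here $s-n=o(s)$, so $n \geq 1$. The integral class
\[
v' = u-nv = (s-n)v + (u-sv)
\]
lies in $\mathcal C$, and $|v'| = O(A+|v||u|^{1/6})$. Take Delaunay weights $w$ and $w'$ for $v$ and $v'$, and apply Proposition \ref{comparison} with $W=nw+w'$. Then $E=2|v'|$, and
\[
\asym(f) = O\big(|v|A + |v|^2|u|^{1/6}\big) = O\big(|u|^{1-1/(3b)} + |u|^{5/6}\big) = O\big(g^{1-1/(3b)}\big). \qedhere
\]
\end{proof}

\section{Signatures of mapping classes}\label{signature section}

Let $f$ be a mapping class of a closed connected surface $S$. It preserves the Hermitian intersection form $\langle x,y\rangle = i\,x\cdot\bar y$ on $H_1(S;\C)$, which has signature $0$.

\begin{defn}
For $0<\theta<1$, consider the Hermitian form
\[
B_f^\theta(x,y) = e^{-\pi i\theta}\langle f_*x,y\rangle + e^{\pi i\theta}\langle x,f_*y\rangle - 2\cos(\pi\theta)\langle x,y\rangle.
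\]
For $l \geq 1$ we set
\[
T_l(f) \coloneqq -\pi l\int_0^1 \sign(B_f^\theta)\cos(2\pi l\theta)\,d\theta,
\]
and we define
\[
U_1 = T_1, \qquad U_2 = T_2-\tfrac12T_1, \qquad U_3 = T_3-\tfrac13T_1, \qquad U_4 = T_4-\tfrac12T_2.
\]
\end{defn}

\begin{defn}
Mapping classes $f$ and $f'$ are \emph{$K$-close} if $d(f,f') \leq K$, or if they act on the same surface and $\rank(f_*-f'_*) \leq K$.
\end{defn}

\begin{lem}\label{stability}
Let $f$ and $f'$ be $K$-close, acting on surfaces $S$ and $S'$ of genus $g$ and $g'$. Then $|g-g'| \leq K$ and $|T_l(f)-T_l(f')| \leq 4lK$. For each $\zeta \in \C$, the dimensions of $\ker(f_*-\zeta)$ and $\ker(f'_*-\zeta)$ differ by at most $4K$.
\end{lem}

\begin{proof}
Let $V=H_1(X_0;\C)$ in the first case of the definition, and $V=\ker(f_*-f'_*)$ in the second. The natural maps from $V$ to $H_1(S;\C)$ and $H_1(S';\C)$ have cokernels of dimension at most $K$. In the first case, this is because the cokernel embeds in $H_1(Y,\partial Y) \cong H^1(Y)$, where $Y$ is the complementary subsurface. The two intersection forms pull back to the same form on $V$, and so do $\langle f_*x,y\rangle$ and $\langle f'_*x,y\rangle$.

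Restriction to a subspace of codimension at most $K$ changes the signature of a Hermitian form by at most $K$. Hence $|\sign B_f^\theta - \sign B_{f'}^\theta| \leq 2K$, which gives the bound on $T_l$. Such a restriction lowers the rank of a sesquilinear form by between $0$ and $2K$. Applying this to $\langle x,y\rangle$ and to $\langle(f_*-\zeta)x,y\rangle$ gives the other two claims.
\end{proof}

\subsection{Maps of finite order}

Let $\rho$ be a mapping class of finite order $m$ on a surface of genus at least $2$. We realize it as a conformal automorphism of order $m$. For $0 \leq t<1$, let $\sigma(t)$ be the signature of $\langle\,,\rangle$ on the $e^{2\pi it}$-eigenspace of $\rho_*$. The eigenspaces are orthogonal, $\sigma(0)=0$, and $\sum_t\sigma(t)=0$. On the $e^{2\pi it}$-eigenspace,
\[
B_\rho^\theta = 4\sin(\pi t)\sin\big(\pi(\theta-t)\big)\,\langle\,,\rangle.
\]
So $\sign B_\rho^\theta = 2\sum_{t<\theta}\sigma(t)$ for all but finitely many $\theta$, and integrating gives $T_l(\rho) = \sum_t\sigma(t)\sin(2\pi lt)$.

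Up to a factor $\pm i$, this is the difference between the traces of $\rho^l$ on holomorphic and on antiholomorphic $1$-forms. The Eichler trace formula \cite[V.2.9]{farkas-kra} therefore gives
\begin{equation}\label{eichler}
T_l(\rho) = \sum_{p \in \mathrm{Fix}(\rho^l)} \cot(\alpha_p/2) \qquad (1 \leq l<m),
\end{equation}
where $\alpha_p$ is the angle by which $\rho^l$ rotates about $p$. We fix the sign convention for angles once and for all so that (\ref{eichler}) holds with a plus sign.

A \emph{branch orbit} of $\rho$ is an orbit with fewer than $m$ points. The next lemma says that each branch orbit contributes substantially to at most one of the four numbers $U_c$.

\begin{lem}\label{types}
Let $\rho$ have order $m>4$ and $k$ branch orbits. To some of the branch orbits one can assign a \emph{type} $(c,q)$, with $c \in \{1,2,3,4\}$ and $q \in \Z\setminus\{0\}$, so that the following hold.
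\begin{enumerate}
\item\label{type sum} For each $c$ we have $\pi U_c(\rho) = m\sum 1/q + O(k)$, where the sum is over the orbits whose type has first entry $c$. The implied constant is absolute.
\item\label{type size} The size of an orbit of type $(c,q)$ divides $c$, and equals $\gcd(c,m)$ if $q=\pm1$.
\item\label{type model} Suppose $m>32$ and $c \leq 4$. If $\rho^c$ fixes the points of an orbit of size $e$ and rotates about them by $\pm2\pi e/m$, then the orbit has type $(c,\pm1)$.
\end{enumerate}
\end{lem}

We prove Lemma \ref{types} in Appendix A.

\section{A rigid family of fibers}\label{rigidity section}

Let $F$ be a sphere with four boundary circles $\partial_1,\dots,\partial_4$. Let $\alpha$ separate $\partial_1,\partial_2$ from $\partial_3,\partial_4$, and let $\beta$ separate $\partial_2,\partial_3$ from $\partial_1,\partial_4$, with $\alpha$ and $\beta$ meeting twice. Let $\phi=\tau_\alpha\tau_\beta^{-1}$, where $\tau$ denotes a Dehn twist.

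In the flat structure with $\alpha$ horizontal and $\beta$ vertical, the two factors are affine, with derivatives $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ \cite{thurston}. Hence $\phi$ is a fully punctured pseudo-Anosov map with four $1$-pronged punctures and dilatation $3+2\sqrt2$. Let
\[
M = F\times[0,1]\,/\,(p,1)\sim(\phi(p),0),
\]
where $\phi$ is the identity near $\partial F$. Let $x$ be the class dual to $F$, and let $\mathcal C$ be the cone containing $x$.

\subsection{The fibers}

The $i$th boundary torus has a basis consisting of $\mu_i=[\partial_i]$ and $d_i=[\{\mathrm{pt}\}\times S^1]$. The group $H_1(M;\Z)$ is generated by the $\mu_i$ and $d_4$, with the single relation $\sum\mu_i=0$. If $\gamma$ is an arc from $\partial_4$ to $\partial_i$, then the square $\gamma\times[0,1]$ shows that $d_i-d_4=\pm(\phi(\gamma)-\gamma)$. The twist $\tau_\alpha$ contributes $\mu_1+\mu_2$ when $i \in \{1,2\}$. The twist $\tau_\beta^{-1}$ contributes $\mu_2+\mu_3$, with the opposite sign, when $i \in \{2,3\}$. After reversing all the $\mu_i$ if necessary, we obtain
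\[
d_1=d_4+\mu_1+\mu_2, \qquad d_2=d_4+\mu_1-\mu_3, \qquad d_3=d_4-\mu_2-\mu_3.
\]
The following table therefore describes $x$ and defines two more classes $a,y \in H^1(M;\Z)$.
\[
\begin{array}{c|rrrr|rrrr}
 & \mu_1 & \mu_2 & \mu_3 & \mu_4 & d_1 & d_2 & d_3 & d_4 \\ \hline
x & 0 & 0 & 0 & 0 & 1 & 1 & 1 & 1 \\
a & 0 & 1 & -1 & 0 & 2 & 2 & 1 & 1 \\
y & 1 & 4 & -3 & -2 & 9 & 8 & 3 & 4
\end{array}
\]

\begin{lem}\label{a in cone}
The class $a$ lies in $\mathcal C$.
\end{lem}

\begin{proof}
Draw $F$ as the annulus $\R/\Z\times[0,1]$, with bottom $\partial_3$ and top $\partial_2$, and with small holes $\partial_4$ and $\partial_1$ at $(0,\frac13)$ and $(0,\frac23)$. Let $\xi$ be the first coordinate. Take $\alpha=\R/\Z\times\{\frac12\}$, and take $\beta$ and the support of $\tau_\beta$ inside the strip $|\xi|<\frac14$. Orient $\xi$ so that $\tau_\alpha$ increases it by an amount that goes from $0$ below $\alpha$ to $1$ above $\alpha$. Then $\xi\circ\phi=\xi+\psi$ for a function $\psi: F \to (-\frac12,\frac32)$ that equals $1$ near $\partial_1,\partial_2$ and $0$ near $\partial_3,\partial_4$.

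Choose a smooth $\chi:[0,1]\to[0,1]$ that equals $0$ near $0$ and $1$ near $1$, with $0 \leq \chi' \leq 2$. Then $\Xi(p,t)=\xi(p)+\chi(t)\psi(p)$ defines a map $M \to \R/\Z$. For $0 \leq s \leq 1$, the closed form $dt+s\,d\Xi$ is positive on $\partial/\partial t$, and so is nonsingular on $M$ and $\partial M$. These forms give a path in $\mathcal C$ from $x$ to $x+[d\Xi]$. The last class agrees with $a$ on $\mu_1,\mu_4,d_1,d_4$, which generate $H_1(M;\Z)$.
\end{proof}

\begin{lem}\label{fiber topology}
Let $u \in \mathcal C$ be primitive. On the $i$th torus, $F_u$ has $\gcd(u(\mu_i),u(d_i))$ punctures, which share $u(d_i)$ prongs equally. Moreover $|u|=\frac12\sum_i u(d_i)$.
\end{lem}

\begin{proof}
The number of punctures is the divisibility of $u$ on the torus, and $\phi_u$ permutes these punctures transitively. At each puncture of $F$, the affine representatives of $\tau_\alpha$ and $\tau_\beta^{-1}$ are obtained from the twists by isotopies that hold still the horizontal direction and the vertical direction, respectively. Both derivatives map the quadrant between these directions into itself. So the isotopy from $\phi$ to its affine representative does not turn the prong around the puncture, and the suspension of the prong meets the $i$th torus in the curve $d_i$. The cross-section $F_u$ meets this curve $u(d_i)$ times, once for each of its prongs. By the Euler--Poincar\'e formula, $-\chi(F_u)$ is half the total number of prongs.
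\end{proof}

\begin{defn}
Fix an integer $n_0 \geq 32$ with $n_0x+y \in \mathcal C$. For integers $r \geq 0$ and $n>n_0$, set
\[
v_r=x+ra, \qquad u_{r,n}=nv_r+y, \qquad N=|v_r|=3r+2.
\]
Both classes lie in $\mathcal C$. They are primitive, since $v_r(d_4-\mu_2)=1$ and $u_{r,n}(\mu_1)=1$. We write $f_{r,n}$ for $f_{u_{r,n}}$, and we put
\[
N_1=2r+1, \qquad N_2=r+1, \qquad N_3=N_4=1.
\]
\end{defn}

For the rest of the paper, all implied constants are absolute.

\begin{lem}\label{example properties}
The maps $f=f_{r,n}$ are pseudo-Anosov, and are $P$-small for a single $P$. If $f$ acts on a surface of genus $g$, then the following hold.
\begin{enumerate}
\item\label{example genus} $2g-2=Nn+O(1)$. If $r=0$ and $n \equiv 10 \pmod{12}$, then $g=n+4$.
\item\label{example eigenspaces} Every eigenspace of $f_*$ has dimension at most $4$.
\item\label{example signatures} $\pi|U_c(f)| = nN_c+O(N)$ for $c=1,2,3,4$.
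\end{enumerate}
\end{lem}

\begin{proof}
Write $u=u_{r,n}$ and $v=v_r$. The boundary curves of $F_v$, and the values of $u$ on them, are as follows.
\[
\begin{array}{c|cccc}
\text{curve} & \mu_1 & (2r+1)\mu_2-rd_2 & (r+1)\mu_3+rd_3 & \mu_4 \\ \hline
\text{number of copies} & 2r+1 & 1 & 1 & r+1 \\
\text{value of } u & 1 & 4 & -3 & -2
\end{array}
\]
The number of punctures of $F_u$ on each torus divides the corresponding value. Since $u(d_i) \geq n$, Lemma \ref{fiber topology} shows that no puncture is $1$-pronged, so $f$ is pseudo-Anosov. The ray of $u$ lies in the compact set of rays spanned by $x$, $a$ and $n_0x+y$. So $|u|\log\lambda(f)$ is bounded, by Theorem \ref{fibered cone}.

We have $|u|=Nn+12$, and there are at most $10$ punctures. This gives the first claim of (\ref{example genus}). If $r=0$ and $n \equiv 10 \pmod{12}$, then the number of punctures is
\[
1+\gcd(4,n+8)+\gcd(3,n+3)+\gcd(2,n+4) = 1+2+1+2 = 6,
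\]
and so $2g-2=2n+6$.

By the Wang sequence, the cokernel of $(\phi_u)_*-\zeta$ on $H_1(F_u;\C)$, for $\zeta \neq 0$, embeds in the first homology of $M$ with coefficients in a local system of rank one. This has dimension at most $4$, because $\pi_1M$ has four generators. As $H_1(S_u;\C)$ is a quotient of $H_1(F_u;\C)$, we obtain (\ref{example eigenspaces}).

Fix Delaunay weights $w_x$, $w_a$, $w_+$ for $x$, $a$, $n_0x+y$. Then
\[
w=w_x+rw_a \qquad\text{and}\qquad W=(n-n_0)w_x+nrw_a+w_+
\]
are Delaunay weights for $v$ and $u$, and $W-nw=w_+-n_0w_x$ does not depend on $r$ or $n$. Since $u$ takes the value $1$ on $H_1(F_v;\Z)$, Proposition \ref{comparison} gives a deck transformation $\rho_0$ of order $n$ with $d(f,\rho_0)=O(N)$.

The branch orbits of $\rho_0$ lie over the $N+2$ punctures of $F_v$. Over a puncture where $u$ takes the value $\pm c$ there are $e=\gcd(c,n)$ points. Near them $\rho_0^c$ is the lift of one full turn, so it rotates by $\pm2\pi e/n$. The sign is the same for all punctures on a given torus. Lemma \ref{types} now gives $\pi|U_c(\rho_0)|=nN_c+O(N)$, and (\ref{example signatures}) follows from Lemma \ref{stability}.
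\end{proof}

\subsection{Classifying the nearby maps of finite order}

The following is our main technical result.

\begin{thm}\label{rigidity}
There is an absolute $\e \in (0,1)$ with the following property. Let $K \geq 1$ satisfy $K+N \leq \e n$. Suppose that $f_{r,n}$ is $K$-close to a mapping class $\rho$ of finite order $m$ on a surface of genus $g'$. Then the number $k$ of branch orbits of $\rho$ satisfies
\[
N/2 \leq k \leq 8K+12.
\]
If $r=0$, then moreover $2g'-2=2m-\sum_{c=1}^4\gcd(c,m)$.
\end{thm}

\begin{proof}
Put $D=K+N$, so that $D/n \leq \e$ is as small as we wish. By Lemmas \ref{stability} and \ref{example properties}, we have $2g'-2=Nn+O(D)$, and the eigenspaces of $\rho_*$ have dimension at most $4K+4$. Hence $2g' \leq m(4K+4)$. In particular $g' \geq 2$ and $m>4$. The Riemann--Hurwitz formula gives $2g'-2 \geq m(k/2-2)$, and therefore $k \leq 8K+12$.

Apply Lemma \ref{types}. Let $k_c$ be the number of orbits whose type has first entry $c$, and let $s_c=|\sum 1/q|$, the sum being over these orbits. Then $s_c \leq k_c$. Since $k=O(D)$, Lemmas \ref{stability}, \ref{types} and \ref{example properties} give
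\begin{equation}\label{signature count}
ms_c = nN_c+O(D) \qquad (c=1,2,3,4).
\end{equation}
In particular each $k_c \geq 1$.

Let $h$ be the genus of the quotient surface. Let $R$ be the sum of $1-e/m$ over the branch orbits without a type, where $e$ is the size of the orbit. An orbit with a type has at most $4$ points, so the Riemann--Hurwitz formula reads
\[
m(2h-2+k_1+k_2+k_3+k_4+R) = Nn+O(D).
\]
Subtract (\ref{signature count}) for $c=1$ and $c=2$. Since $N_1+N_2=N$, we get
\begin{equation}\label{defect}
m\big[\,2h+R+(k_1-s_1)+(k_2-s_2)+(k_3-1)+(k_4-1)\,\big] = O(D).
\end{equation}
Each of the six terms in brackets is either $0$ or at least $\frac12$. For $k_c-s_c$, this is because it vanishes when the numbers $q$ are all $1$ or all $-1$, and otherwise some $|q| \geq 2$ or two signs differ.

By (\ref{defect}) we have $m(k_3-1)=O(D)$, and by (\ref{signature count}) we have $mk_3 \geq n-O(D)$. Hence $m \geq n-O(D)$. The bracket in (\ref{defect}) is therefore $O(\e)$, and so it is $0$. We conclude that the quotient is a sphere, that every branch orbit has a type, that $k_3=k_4=1$, and that $s_c=k_c$ for $c=1,2$.

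Since $2N_2-N_1=1$, equation (\ref{signature count}) now gives $m(2k_2-k_1)=n+O(D)$. So $2k_2-k_1$ is a positive integer, and $m \leq n+O(D)$. Thus $m=n(1+O(\e))$, and (\ref{signature count}) becomes
\[
s_c=N_c\big(1+O(\e)\big) \qquad (c=1,2,3,4).
\]
For $c=3,4$ this forces $q=\pm1$. For $c=1,2$ it gives $k \geq k_1+k_2 \geq N/2$.

If $r=0$, it also gives $k_1=k_2=1$. There are then exactly four branch orbits, of types $(c,\pm1)$ for $c=1,2,3,4$. By Lemma \ref{types}(\ref{type size}) their sizes are $\gcd(c,m)$, and the last claim is the Riemann--Hurwitz formula.
\end{proof}

\section{The failure of the symmetry conjecture}\label{proof section}

\begin{proof}[Proof of Theorem \ref{intro main}]
For large $g \equiv 2 \pmod{12}$, put $n=g-4$ and $f_g=f_{0,n}$. By Lemma \ref{example properties}, this is a pseudo-Anosov map of $S_g$. The rays of $u_{0,n}$ converge to the ray of $x$, and $|u_{0,n}|=2g+4$. So Theorem \ref{fibered cone} gives
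\[
\lambda(f_g)^{2g-2} \to (3+2\sqrt2)^{|x|} = 17+12\sqrt2.
\]

Suppose that $\rho$ has finite order $m$ and that $\rank((f_g)_*-\rho_*) \leq \e n-2$. Then Theorem \ref{rigidity} shows that (\ref{model genus}) holds. Write it as $2(m-g)+2=G(m)$, where $G(m)=\sum_{c=1}^4\gcd(c,m)$. Since $4 \leq G(m) \leq 10$, we have $1 \leq m-g \leq 4$. All four cases are impossible:
\[
\begin{array}{c|cccc}
m-g & 1 & 2 & 3 & 4 \\ \hline
m \bmod 12 & 3 & 4 & 5 & 6 \\
2(m-g)+2 & 4 & 6 & 8 & 10 \\
G(m) & 6 & 8 & 4 & 8
\end{array}
\]
This proves the rank bound, with $c=\e/2$.

Finally, if $h_i$ is supported on $Y_i$, then the image of $(h_i)_*-1$ lies in the image of $H_1(Y_i;\Q)$. So $f_g=\rho h_1\cdots h_k$ implies
\[
\rank((f_g)_*-\rho_*) \leq \sum_i \rank((h_i)_*-1) \leq \sum_i \dim H_1(Y_i;\Q). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro asymmetry}(\ref{lower})]
For large $n$, choose $r$ so that $\e n/4 \leq N \leq \e n/2$. Let $f=f_{r,n}$ and $K=\max(1,\asym(f))$. Either $K>\e n/2$, or Theorem \ref{rigidity} applies and gives $8K+12 \geq N/2 \geq \e n/8$. In both cases $\asym(f) \geq \e n/100$ once $n$ is large. By Lemma \ref{example properties}, the map $f$ is $P$-small, and its genus tends to infinity and is at most $n^2$.
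\end{proof}

\begin{rem}
Filling punctures preserves finite order and does not enlarge supports. So the fully punctured maps $\phi_{u_{0,n}}$ also disprove the version of the conjecture for punctured surfaces, in which $2g-2$ is replaced by $|\chi|$.
\end{rem}

\begin{rem}
The two lower bounds have different causes. The maps of Theorem \ref{intro main} have bounded asymmetry, by Proposition \ref{comparison}, but their symmetric models have the wrong genus. The maps of Theorem \ref{intro asymmetry}(\ref{lower}) have asymmetry comparable to $\sqrt g$, because their symmetric models need many branch points. We do not know the best exponent in Theorem \ref{intro asymmetry}, nor whether the conjecture holds when maps of finite order are replaced by maps of zero entropy.
\end{rem}

\appendix
\section{Cotangent sums}

This appendix uses only formula (\ref{eichler}).

\begin{proof}[Proof of Lemma \ref{types}]
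Consider a branch orbit of size $e$, and put $\nu=m/e$. The map $\rho^e$ rotates about each of its points by $2\pi b/\nu$, for some $b$ prime to $\nu$. The orbit contributes to $T_l$ only if $e$ divides $l$. If $e>4$, it contributes nothing to $T_1,\dots,T_4$, and we give it no type.

Suppose $e \leq 4$. For $1 \leq j \leq 4/e$, let $q_j$ be a residue of $jb$ modulo $\nu$ of least absolute value. It is nonzero because $je<m$. The function $\cot\theta-1/\theta$ is bounded for $0<|\theta| \leq \pi/2$, so the contribution of the orbit to $\pi T_{je}$ is
\[
\pi e\cot(\pi q_j/\nu) = m/q_j+O(1).
\]
Call $j$ \emph{resonant} if $|q_j|<\nu/8$. If $j$ is not resonant, the contribution is $O(1)$. If no $j$ is resonant, we give the orbit no type. Otherwise let $j_0$ be the least resonant index, and give the orbit the type
\[
(c,q)=(j_0e,\,q_{j_0}).
\]

If $j=ij_0 \leq 4/e$, then $|iq|<\nu/2$, and so $q_j=iq$. We claim that every resonant $j$ is a multiple of $j_0$. The integers $jq$ and $j_0q_j$ are congruent modulo $\nu$ and smaller than $\nu/2$ in absolute value, so they are equal. Write $j_1=\gcd(j,j_0)=Aj+Bj_0$ with $A,B \in \Z$. Then
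\[
j_1b \equiv Aq_j+Bq = (j_1/j_0)\,q \pmod\nu.
\]
Hence $j_1$ is resonant, and $j_1=j_0$ as claimed.

It follows that for $l \leq 4$, the contribution of the orbit to $\pi T_l$ is $(m/q)(c/l)+O(1)$ if $c$ divides $l$, and $O(1)$ otherwise. By the definition of $U_1,\dots,U_4$, its contribution to $\pi U_c$ is $m/q+O(1)$, and its contribution to each of the other three is $O(1)$. Summing over the orbits proves (\ref{type sum}).

Clearly $e$ divides $c$. If $q=\pm1$, then $j_0$ is prime to $\nu$, so $\gcd(c,m)=e\gcd(j_0,\nu)=e$. This proves (\ref{type size}).

Under the hypotheses of (\ref{type model}) we have $\nu>8$ and $q_{c/e}=\pm1$. So $c/e$ is resonant, and $c/e=ij_0$ with $iq_{j_0}=\pm1$. Hence $i=1$, and the type is $(c,\pm1)$.
\end{proof}

\end{document}
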